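# Deformations of categories form a formal moduli problem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a compactly generated linear category whose Ext groups between compact objects vanish in high degrees, such as the derived category of a proper dg algebra. In characteristic $p$ we prove that its deformations over animated Artinian rings, of equal or mixed characteristic, form a formal moduli problem. In characteristic zero the corresponding statement for compactly generated deformations fails for a four-dimensional algebra. We also determine the complete local rings over which the curvature of every deformation of a cohomologically bounded above algebra can be removed by changing the generator. They are exactly the regular rings and the rings of positive residue characteristic.

## 1. Introduction

Let $\mathcal C$ be a compactly generated $k$-linear stable $\infty$-category, for example the derived category $D(A)$ of a dg algebra. Following Lurie, call $\mathcal C$ *tame* if, for all compact $X,Y$, we have $\operatorname{Ext}^i(X,Y)=0$ for $i\gg0$.

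Given $R\to k$, let $\operatorname{Def}_{\mathcal C}(R)$ be the space of $R$-linear presentable stable categories $\mathcal D$ with an equivalence $\mathcal D\otimes_Rk\simeq\mathcal C$. Let $\operatorname{Def}^c_{\mathcal C}(R)$ be the subspace on which $\mathcal D$ is compactly generated. For $\mathcal C=D(A)$ and $R$ Artinian, the latter are the Morita deformations of $A$.

**Problem.** *For tame $\mathcal C$, do these deformations form a formal moduli problem? In particular, is the tangent space $HH^2(\mathcal C)$, is $HH^3(\mathcal C)$ a complete obstruction space, and do versal deformations exist?*

The difficulty is that a Hochschild class gives only a curved deformation, to which a generator need not lift.

### Previous results

- A bijection between first-order deformations and $HH^2(A)$, for $H^*(A)$ bounded above, was announced in 2005 [Ke]. Keller and Lowen [KL] proved injectivity under this hypothesis. They showed that surjectivity fails for the non-tame algebra $k[u^{\pm1}]$.
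- Lurie proved that for tame $\mathcal C$ the gluing maps of $\operatorname{Def}^c_{\mathcal C}$ are inclusions of connected components [SAG, Theorem 16.6.7.3]. Moore [Mo] extends this to mixed characteristic. Lurie obtains a formal moduli problem when $\mathcal C$ is also generated by compact objects $X$ with $\operatorname{Ext}^{\ge2}(X,X)=0$ [DAG X, §5.3].
- Lowen and Van den Bergh treated deformations of schemes [LV1].
- Over $k[[t]]$, curvature can be removed whenever $H^*(A)$ is bounded above, by Lowen–Van den Bergh [LV2] and Blanc–Katzarkov–Pandit [BKP]. Over $k[t]/t^n$, [LV2] requires the deformation to extend one order further. The authors of [BKP] point out that their argument does not carry over to $k[t]/t^2$.

Other work changes the objects being deformed, by allowing curvature [Kr, Le, LL] or adding a t-structure (see [Iw]). Recent applications [Mo, Ku] replace $\operatorname{Def}_{\mathcal C}$ by its formal completion, whose points are not a priori categories.

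### New results

Let $k$ be a Noetherian commutative ring. A *thickening* of $k$ is a connective $E_\infty$-ring $R$ over $k$ such that $\pi_0R$ is Noetherian, $\pi_0R\to k$ is surjective with nilpotent kernel, and $\bigoplus_j\pi_jR$ is finitely generated over $\pi_0R$. An *animated thickening* is an animated (simplicial commutative) ring with these properties. When $k$ is a field, these are the animated Artinian local rings with residue field $k$.

**Theorem A.** *Suppose that some positive integer is zero in $k$. Let $\mathcal C$ be a compactly generated $k$-linear stable category.*

1. *For every animated thickening $R$, we have $\operatorname{Def}^c_{\mathcal C}(R)=\operatorname{Def}_{\mathcal C}(R)$.*
2. *Suppose $\mathcal C$ is tame. Let $R=R_1\times_{R_0}R_2$ be a pullback of animated thickenings along maps that are surjective on $\pi_0$. Then*
$$\operatorname{Def}_{\mathcal C}(R)\xrightarrow{\ \sim\ }\operatorname{Def}_{\mathcal C}(R_1)\times_{\operatorname{Def}_{\mathcal C}(R_0)}\operatorname{Def}_{\mathcal C}(R_2).$$

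**Corollary B.** *Let $k$ be a field of characteristic $p>0$ and let $\mathcal C$ be tame. Then $\operatorname{Def}_{\mathcal C}$ is a formal moduli problem on animated Artinian rings, and:*

1. *First-order deformations are classified by $HH^2(\mathcal C)$.*
2. *Let $R'\to R$ be a surjection of Artinian local rings with residue field $k$, whose kernel $J$ is killed by the maximal ideal. A deformation over $R$ lifts to $R'$ if and only if a canonical class in $HH^3(\mathcal C)\otimes J$ vanishes. The lifts then form a torsor under $HH^2(\mathcal C)\otimes J$.*
3. *If $\dim HH^2(\mathcal C)<\infty$, then $\pi_0\operatorname{Def}_{\mathcal C}$ has a hull on Artinian $\Lambda$-algebras, for any complete Noetherian local ring $\Lambda$ with residue field $k$. This applies to smooth proper $\mathcal C$, whose deformations are again smooth and proper.*

For example, when $k$ is perfect, a smooth proper dg algebra lifts to $W_2(k)$ up to Morita equivalence exactly when one class in $HH^3$ vanishes.

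Now let $(R,\mathfrak m,k)$ be a Noetherian local ring. A *curved deformation* of a dg $k$-algebra $A$ is a degreewise flat graded $R$-algebra $\mathcal A$, with a derivation $d$ of degree $1$ and an element $h\in\mathfrak m\mathcal A$ of degree $2$, such that
$$d^2=[h,-],\qquad dh=0,\qquad \mathcal A/\mathfrak m\mathcal A=A.$$
A *curved module* is a graded left $\mathcal A$-module $M$ with a compatible derivation $d_M$ satisfying $d_M^2=h$. We say that $M$ *realizes* $\mathcal A$ if it is degreewise $R$-flat and $M/\mathfrak mM$ is a compact generator of $D(A)$.

**Theorem C.** *For a complete Noetherian local ring $(R,\mathfrak m,k)$, the following are equivalent.*

1. *$R$ is regular or $\operatorname{char}k>0$.*
2. *Every curved deformation over $R$ of a dg algebra with bounded above cohomology is realized by a module $M$ that is finite free over $\mathcal A$ and has homotopically projective reduction.*
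3. *Every curved deformation over $R$ of a finite-dimensional graded algebra is realized by some module.*

In (2), $\operatorname{End}_{\mathcal A}(M)^{op}$ is an uncurved dg algebra whose reduction is Morita equivalent to $A$.

**Theorem D.** *Let $k$ be a field of characteristic zero, $A=H^*(S^2\vee S^2\vee S^3;k)$ and $\mathcal C=D(A)$. The map*
$$\pi_0\operatorname{Def}^c_{\mathcal C}\big(k[s,t]/(s,t)^2\big)\longrightarrow\pi_0\operatorname{Def}^c_{\mathcal C}(k[s]/s^2)\times\pi_0\operatorname{Def}^c_{\mathcal C}(k[t]/t^2)$$
*is not surjective. Hence $\operatorname{Def}^c_{\mathcal C}$ is not a formal moduli problem and has no hull.*

We also show that in characteristic zero the Keller–Lowen map is not surjective for $H^*(S^2\vee S^3;k)$.

These counterexamples are proper but not smooth. We do not decide the smooth and proper case in characteristic zero. We also make no claim about general $E_2$ or $E_\infty$ base rings.

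### Method

We start from van de Kreeke's *curvature optimization* [Kr]: keep curved objects, and twist them repeatedly until the remaining curvature lies in cohomology. We run this procedure after tensoring with a finite free commutative dg $R$-algebra $F$, filtering by the degree in $F$. If $H_0F=k$, the remaining curvature lies in
$$\bigoplus_{j\ge1}H^{j+2}(A)\otimes_kH_j(F).$$
The first factor vanishes for large $j$. In positive characteristic we can choose $F$ so that the second vanishes for all other $j$.

Taking $F$ to be the Koszul complex of $t\in k[[t]]$ recovers the two-sided cone of [LV2]. The idea of pushing a generator forward from a finite algebra appears in Toën's work [To].

Categories are graded cohomologically and base rings homologically. "Bounded above" refers to the cohomological grading. Commutators are graded. We write $\operatorname{Loc}(Z)$ for the localizing subcategory generated by $Z$. We use the standard fact that if $X,Z$ are compact and $X\in\operatorname{Loc}(Z)$, then $X$ lies in the thick subcategory generated by $Z$.

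## 2. Finite approximations to the residue ring

A *strict dg ring* is a graded commutative dg ring, in homological degrees $\ge0$, in which odd elements square to zero. The normalized chains of a simplicial commutative ring, with the shuffle product, form a strict dg ring representing its underlying $E_\infty$-ring.

**Lemma 2.1.** *Let $R$ be a strict dg ring with $H_0R$ Noetherian and each $H_jR$ finitely generated. Let $k=H_0R/I$, where $I$ contains an integer $\ell\ge2$. There is a sequence of strict dg rings*
$$R\to F^{(0)}\to F^{(1)}\to\cdots,$$
*each finite semifree as an $R$-module, such that*
$$H_0F^{(N)}=k,\qquad H_jF^{(N)}=0\quad(0<j\le N).$$
*In particular, $\operatorname{colim}F^{(N)}\simeq k$.*

*Proof.* We use Tate's process of killing cycles [Ta], truncating each polynomial variable as it is adjoined.

Let $F^{(0)}$ be the Koszul algebra on lifts of a finite generating set of $I$ that includes $\ell$. It contains an element $e$ of degree $1$ with $\partial e=\ell$.

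Let $F$ be a strict $F^{(0)}$-algebra, finite semifree over $R$, and let $\zeta\in F_j$ be a cycle with $j\ge1$. Adjoin a variable $T$ of degree $j+1$ with $\partial T=\zeta$.

If $j$ is even, take $T$ exterior and put $F'=F\oplus FT$.

If $j$ is odd, take $T$ polynomial and put
$$w=T^\ell-e\zeta T^{\ell-1}.$$
This element is homogeneous of even degree. Since $\zeta^2=0$,
$$\partial w=\ell\zeta T^{\ell-1}-\ell\zeta T^{\ell-1}-(\ell-1)e\zeta^2T^{\ell-2}=0.$$
Put $F'=F[T]/(w)$. Since $w$ is monic, $F'$ has the semifree $F$-basis $1,T,\dots,T^{\ell-1}$.

In both cases $H_iF'=H_iF$ for $i<j$, and $H_jF'=H_jF/k[\zeta]$, where $k[\zeta]$ denotes the submodule generated by the class of $\zeta$. All homology modules remain finitely generated. Finitely many such steps therefore kill $H_{N+1}F^{(N)}$ and produce $F^{(N+1)}$. ∎

## 3. Removing curvature

We prove (1)⇒(2) of Theorem C. Let $\mathcal A$ be a curved deformation of $A$, and choose $N\ge0$ with $H^i(A)=0$ for $i>N$.

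If $R$ is regular, let $F$ be the Koszul algebra on a regular system of parameters. If $\operatorname{char}k>0$, take $F=F^{(N)}$ from Lemma 2.1. In either case $F$ is finite free over $R$, $F_0=R$, $H_0F=k$, and
$$H^{j+2}(A)\otimes_kH_j(F)=0\qquad\text{for all }j\ge1.\tag{1}$$

The algebra $\mathcal A\otimes_RF$ has the derivation $D=d+\partial$, with Koszul signs, and $D^2=[h,-]$. We say that $\mathcal A\otimes F_j$ has *weight* $j$.

**Lemma 3.1.** *There is an element $a\in\mathcal A\otimes F$ of degree $1$ and weight $\ge1$ with $h+Da+a^2=0$.*

*Proof.* For $a$ of degree $1$ put $\Theta(a)=h+Da+a^2$. Direct calculation gives
$$D\Theta(a)+[a,\Theta(a)]=0,\qquad \Theta(a-u)=\Theta(a)-Du-[a,u]+u^2.\tag{2}$$

Start with $a=0$ and $j=0$. Suppose that $a$ has weight $\ge1$ and that $\Theta(a)=\Theta_j+\Theta_{j+1}+\cdots$ has weight $\ge j$. The first identity in (2), in weights $j-1$ and $j$, says
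$$\partial\Theta_j=0,\qquad d\Theta_j+\partial\Theta_{j+1}=0.$$
By flatness, the $\partial$-homology of $\mathcal A\otimes F$ is $A\otimes_kH_*(F)$. So $\Theta_j$ defines a $d$-cocycle in $A^{j+2}\otimes_kH_j(F)$. For $j=0$ this cocycle is zero, since $h\in\mathfrak m\mathcal A$. For $j\ge1$ it is a coboundary, by (1). Hence
$$\Theta_j=dc+\partial b,\qquad c\in\mathcal A^{j+1}\otimes F_j,\quad \partial c=0,\quad b\in\mathcal A^{j+2}\otimes F_{j+1},$$
with $c=0$ if $j=0$.

Put $u=c+b$. Then $Du=\Theta_j+db$, and $db$, $[a,u]$ and $u^2$ all have weight $\ge j+1$. By (2), $\Theta(a-u)$ has weight $\ge j+1$. The procedure terminates because $F$ is bounded. ∎

Define
$$M=\mathcal A\otimes_RF,\qquad d_M(v)=Dv-(-1)^{|v|}va.$$
Then $d_M^2v=hv-v\Theta(a)=hv$. Thus $M$ is a curved module, finite free over $\mathcal A$.

**Lemma 3.2.** *The reduction $\bar M=M/\mathfrak mM$ is a homotopically projective compact generator of $D(A)$.*

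*Proof.* Put $\bar F=F\otimes_Rk$ and $\mathfrak a=\bar F_{\ge1}$. Since $\partial\bar F_1=0$, this is a nilpotent dg ideal with quotient $k$. Since $\bar F$ is graded commutative, $\bar M$ is a dg $(A,\bar F)$-bimodule. For a dg $\bar F$-module $W$ put
$$\Phi(W)=\bar M\otimes_{\bar F}W.$$
Its underlying graded module is $A\otimes_kW$, so $\Phi$ preserves short exact sequences. If $\mathfrak aW=0$, the twist by $a$ disappears and $\Phi(W)=A\otimes_kW$ as a dg module.

The powers of $\mathfrak a$ give $\bar M=\Phi(\bar F)$ a finite filtration whose quotients have the form $A\otimes V$, with $V$ a finite-dimensional complex. Hence $\bar M$ is homotopically projective and compact. Likewise, filtering $W$ by the $\mathfrak a^iW$ shows that
$$W_j=0\ \text{ for }j<n\quad\Longrightarrow\quad H^i\Phi(W)=0\ \text{ for }i>N-n.\tag{3}$$

We claim that $\Phi(W)$ is acyclic whenever $W$ is acyclic and lies in homological degrees $\ge0$. Let $Z_j\subset W_j$ be the cycles, and consider the dg submodules $\tau_{\ge j}W=Z_j\oplus W_{>j}$. Their successive quotients
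$$W_{j+1}/Z_{j+1}\xrightarrow{\ \sim\ }Z_j$$
are acyclic. They are killed by $\mathfrak a$, because $\bar F_1Z_j\subset Z_{j+1}$. Therefore $\Phi(\tau_{\ge n}W)\to\Phi(W)$ is a quasi-isomorphism for every $n$. The claim follows from (3).

Choose a semifree $\bar F$-resolution $Q\to k$ in homological degrees $\ge0$. Applying the claim to its kernel gives $\Phi(Q)\simeq\Phi(k)=A$. Since $Q$ is semifree, $\Phi(Q)\in\operatorname{Loc}(\bar M)$. Thus $\bar M$ generates. ∎

This proves (1)⇒(2) of Theorem C, and (2)⇒(3) is immediate. The remaining implication is proved in §6.

## 4. Compact generation

In §§4–5, tensor products and Hom complexes are derived. A *small category* means a small idempotent-complete stable $\infty$-category.

For a small $R$-linear category $\mathsf D$ and an $R$-algebra $S$, write $\mathsf D_S$ for the compact objects of $\operatorname{Ind}(\mathsf D)\otimes_RS$. It is thickly generated by the objects $Y\otimes S$ with $Y\in\mathsf D$, and
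$$\operatorname{Hom}(Y\otimes S,Y'\otimes S)=\operatorname{Hom}(Y,Y')\otimes_RS.$$

**Lemma 4.1.** *Let $R$ be a thickening of $k$.*

1. *Let $M$ be an object of an $R$-linear presentable stable category $\mathcal D$. If its image in $\mathcal D\otimes_Rk$ is zero, or is compact, then so is $M$.*
2. *An $R$-module $M$ is bounded above if $M\otimes_Rk$ is.*
3. *An $R$-linear functor $G:\mathsf D\to\mathsf D'$ of small categories is an equivalence if $G_k$ is.*

*Proof.* The $R$-module $R$ has a finite filtration with quotients $V[j]$, where $V$ is a discrete $k$-module and $j\ge0$. So every $M$ has a finite functorial filtration with quotients
$$(M\otimes_Rk)\otimes_kV[j].\tag{4}$$
This proves (2) and the vanishing statement in (1). For compactness, apply the filtration to the second argument of $\operatorname{Hom}(M,-)$ and use adjunction.

In (3), $G$ is fully faithful by (1), applied to the cones of the maps on Hom complexes. If $M\in\operatorname{Ind}\mathsf D'$ is right orthogonal to the image of $G$, then $M\otimes k$ is right orthogonal to the image of $G_k$. Hence $M\otimes k=0$ and $M=0$. So the image of $G$ generates, and $G$ is an equivalence by idempotent completeness. ∎

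The next lemma is a case of Efimov's theorem that compact objects commute with filtered colimits of dualizable categories [Ef]. We recall the argument.

**Lemma 4.2.** *Let $\mathcal D$ be a dualizable $R$-linear presentable stable category, and let $S=\operatorname{colim}S_N$ be a sequential colimit of $E_\infty$-$R$-algebras. Every compact object of $\mathcal D\otimes_RS$ comes from a compact object of some $\mathcal D\otimes_RS_N$.*

*Proof.* For a small category $\mathsf K$, the formula for Hom complexes gives $\mathsf K_S=\operatorname{colim}\mathsf K_{S_N}$, since filtered colimits preserve idempotent completeness.

Because $\mathcal D$ is dualizable, the colimit functor $\operatorname{Ind}(\mathsf K)\to\mathcal D$, with $\mathsf K=\mathcal D^\kappa$ and $\kappa$ large, has a fully faithful left adjoint [Ef; SAG, §D.7]. The quotient of $\operatorname{Ind}(\mathsf K)$ by this copy of $\mathcal D$ is a smashing localization. It therefore has the form $\operatorname{Ind}(\mathsf Q)$, and the quotient functor preserves compact objects.

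The inclusion, the quotient functor and their right adjoints preserve colimits and are $R$-linear. So this localization sequence is preserved by base change. For every $R$-algebra $S'$, the compact objects of $\mathcal D\otimes_RS'$ thus form the kernel of $\mathsf K_{S'}\to\mathsf Q_{S'}$. Kernels commute with filtered colimits. ∎

*Proof of Theorem A(1).* Let $\mathcal D\otimes_Rk\simeq\mathcal C$. By (4), $R$ lies in the thick tensor ideal generated by $k$; that is, $R\to k$ is descendable. Linear presentable stable categories satisfy descent along descendable maps [Ma, §3; SAG, §D.3]. An object of a limit of symmetric monoidal categories is dualizable if all its components are. Since $\mathcal C$ is dualizable over $k$, it follows that $\mathcal D$ is dualizable over $R$.

Let $X\in\mathcal C$ be compact. By Lemmas 2.1 and 4.2, there are an algebra $F=F^{(N)}$ and a compact object $Y\in\mathcal D\otimes_RF$ with $X\simeq Y\otimes_Fk$. The underlying object $Z\in\mathcal D$ of $Y$ is compact: restriction of scalars has the right adjoint $\operatorname{Hom}_R(F,-)$, which preserves colimits because $F$ is perfect over $R$.

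The $F$-module $k$ lies in $\operatorname{Loc}(F)$. Hence the underlying object of $X$ in $\mathcal D$ lies in $\operatorname{Loc}(Z)$. As $X$ varies, these underlying objects generate $\mathcal D$, by (4). So the compact objects $Z$ generate $\mathcal D$. ∎

## 5. Gluing deformations

Assume that $\mathcal C$ is tame, and let $\mathsf C$ be its category of compact objects. By Theorem A(1), it suffices to study deformations of $\mathsf C$ as a small category.

### 5.1. Reduction to lifting generators

This reduction follows Lurie [SAG, §16.6]. We use Milnor patching in the following form [SAG, §16.2].

> Let $R=R_1\times_{R_0}R_2$ be a pullback of connective $E_\infty$-rings along $\pi_0$-surjections. Let $M_i$ be bounded above $R_i$-modules with equivalences $M_1\otimes_{R_1}R_0\simeq M_0\simeq M_2\otimes_{R_2}R_0$. Then $(M_1\times_{M_0}M_2)\otimes_RR_i\simeq M_i$.

For such a pullback of thickenings, a *gluing datum* consists of deformations $\mathsf D_i$ of $\mathsf C$ over $R_i$, for $i=0,1,2$, with equivalences of deformations $(\mathsf D_1)_{R_0}\simeq\mathsf D_0\simeq(\mathsf D_2)_{R_0}$. Put $\mathsf E=\mathsf D_1\times_{\mathsf D_0}\mathsf D_2$. This is a small $R$-linear category.

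**Lemma 5.1.**

1. *If the datum comes from a deformation $\mathsf D$ over $R$, then $\mathsf D\to\mathsf E$ is an equivalence.*
2. *If the image of $\mathsf E\to\mathsf C$ thickly generates $\mathsf C$, then $\mathsf E_{R_i}\to\mathsf D_i$ is an equivalence for each $i$.*

*Proof.* The Hom complexes of $\mathsf D_i$ are bounded above by Lemma 4.1(2). Those of $\mathsf E$ are their fibre products. Milnor patching shows that $\mathsf E_k\to\mathsf C$ is fully faithful. In both cases its image generates, so it is an equivalence. Now apply Lemma 4.1(3). ∎

### 5.2. Obstructions for objects

Fix $X\in\mathsf C$. For a discrete $k$-module $V$ put
$$E^i(V)=H^i\big(\operatorname{End}(X)\otimes_kV\big).$$

**Lemma 5.2.** *Let $S$ be a thickening with $\pi_0S=k$, let $\mathsf D$ be a deformation over $S$, and let $j\ge1$. A lift $Y$ of $X$ over $\tau_{\le j-1}S$ has an obstruction*
$$o(Y)\in E^{j+2}(\pi_jS),$$
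*which vanishes exactly when $Y$ lifts over $\tau_{\le j}S$. In that case the equivalence classes of lifts of $Y$ form a torsor under $E^{j+1}(\pi_jS)$. Both statements are natural under base change in $S$.*

*Proof.* For a bounded connective $k$-complex $W$ with finitely generated homology, let $L(W)$ be the pointed space of lifts of $X$ to $\mathsf C_{k\oplus W}$. Apply Lemma 5.1(1) to $k\oplus W=k\times_{k\oplus W[1]}k$. This gives natural equivalences
$$L(W)\simeq\Omega L(W[1])\simeq\Omega^\infty\big(\operatorname{End}(X)\otimes_kW[1]\big).$$
The second holds because the loop space consists of the automorphisms of the trivial lift that reduce to the identity.

Put $V=\pi_jS$. There is a Postnikov pullback square, natural in $S$ [HA, §7.4.1]:
$$\tau_{\le j}S\simeq\tau_{\le j-1}S\times_{k\oplus V[j+1]}k.$$
The object $Y$ determines a point of $L(V[j+1])$. By Lemma 5.1(1), lifts of $Y$ are paths from this point to the base point. Finally, $\pi_0L(V[j+1])=E^{j+2}(V)$ and $\pi_1L(V[j+1])=E^{j+1}(V)$. ∎

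### 5.3. Lifting generators

The following proposition is the intrinsic form of Lemmas 3.1 and 3.2.

**Proposition 5.3.** *In the situation of Theorem A(2), for every gluing datum the image of $\mathsf E\to\mathsf C$ thickly generates $\mathsf C$.*

*Proof.* Fix $X\in\mathsf C$ and choose $N\ge1$ with $\operatorname{Ext}^i(X,X)=0$ for $i>N$. Then $E^i(V)=0$ for all $i>N$ and all $V$. Apply Lemma 2.1 to $R$ and put
$$F=F^{(N)},\qquad S_i=F\otimes_RR_i.$$
The algebra $F$ is perfect over $R$, and $\pi_0R\to\pi_0R_i$ is surjective. So each $S_i$ is a thickening with $\pi_0S_i=k$. Moreover $F=S_1\times_{S_0}S_2$.

We have $\pi_jF=0$ for $1\le j\le N$, and $\pi_0F\to\pi_0S_1$ is injective. The Mayer–Vietoris sequence therefore gives
$$\pi_jS_1\oplus\pi_jS_2\xrightarrow{\ \sim\ }\pi_jS_0\qquad(1\le j\le N).\tag{5}$$

By induction on $j$, we construct lifts of $X$ to the categories $(\mathsf D_i)_{\tau_{\le j}S_i}$, for $i=1,2$, with an equivalence between the induced lifts over $\tau_{\le j}S_0$. For $j=0$ take $X$ itself.

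Suppose the lifts have been constructed at stage $j-1$. Their obstructions $o_1,o_2$ have the same image in $E^{j+2}(\pi_jS_0)$.

If $j\le N$, then by (5) the groups $E^{j+2}(\pi_jS_1)$ and $E^{j+2}(\pi_jS_2)$ embed in $E^{j+2}(\pi_jS_0)$ as complementary summands. Hence $o_1=o_2=0$. Choose lifts on both sides. Their images differ by an element of
$$E^{j+1}(\pi_jS_0)=E^{j+1}(\pi_jS_1)\oplus E^{j+1}(\pi_jS_2).$$
We can therefore modify the two lifts so that their images agree.

If $j>N$, all the groups in Lemma 5.2 vanish. The lifts exist and their images agree automatically.

The $S_i$ are truncated, so after finitely many steps we obtain
$$Y\in(\mathsf D_1)_{S_1}\times_{(\mathsf D_0)_{S_0}}(\mathsf D_2)_{S_2}$$
lifting $X$. Restriction of scalars along $R_i\to S_i$ commutes with base change. It preserves compact objects because $F$ is perfect over $R$. So $Y$ has an underlying object $Z\in\mathsf E$.

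Put $\bar F=F\otimes_Rk$. The image $\bar Z\in\mathsf C$ of $Z$ is an $\bar F$-module with $\bar Z\otimes_{\bar F}k\simeq X$. The $\bar F$-module $k$ lies in $\operatorname{Loc}(\bar F)$, so $X\in\operatorname{Loc}(\bar Z)$. Both objects are compact. Hence $X$ lies in the thick subcategory generated by $\bar Z$. ∎

*Proof of Theorem A(2).* Base change sends a deformation over $R$ to a gluing datum. By Lemma 5.1 and Proposition 5.3, the fibre product construction is inverse to it. ∎

*Proof of Corollary B.* The space $\operatorname{Def}_{\mathcal C}(k)$ is contractible, and Theorem A(2) is the gluing axiom of a formal moduli problem. For finite-dimensional $V$ and $n\ge0$ it gives
$$\operatorname{Def}_{\mathcal C}(k\oplus V[n])\simeq\Omega^2\operatorname{Def}_{\mathcal C}(k\oplus V[n+2]).$$
The right side consists of the automorphisms of the identity functor of the trivial deformation that reduce to the identity. Thus
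$$\pi_i\operatorname{Def}_{\mathcal C}(k\oplus V[n])=HH^{n+2-i}(\mathcal C)\otimes V.$$
This proves (1). For (2), write $R'=R\times_{k\oplus J[1]}k$ in animated rings and apply Theorem A(2).

For any map $R''\to R$ we have $R''\times_RR'=R''\times_{k\oplus J[1]}k$. So $\operatorname{Def}_{\mathcal C}$ preserves this pullback too. Passing to $\pi_0$ gives Schlessinger's conditions (H1) and (H2). Together with finite-dimensionality of the tangent space, they imply that a hull exists [Sch, Theorem 2.11].

A smooth proper category is tame and has finite-dimensional Hochschild cohomology. Its deformations are proper and smooth by Lemma 4.1(1), applied to the Hom complexes and to the diagonal bimodule. ∎

## 6. Characteristic zero

### 6.1. A trace obstruction

Let $(R,\mathfrak m,k)$ be a local ring with a relation $\sum_{i=1}^nr_it_i=0$, where $r_i,t_i\in\mathfrak m$. Define
$$\mathcal A=R\oplus Ry_1\oplus\dots\oplus Ry_n\oplus Rz,\qquad |y_i|=2,\quad|z|=3,$$
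with all products among the $y_i$ and $z$ equal to zero, and put
$$dy_i=r_iz,\qquad dz=0,\qquad h=\sum t_iy_i.\tag{6}$$
Then $dh=0$ and $d^2=0=[h,-]$. So $\mathcal A$ is a curved deformation of
$$A=H^*\big((S^2)^{\vee n}\vee S^3;k\big).$$

**Proposition 6.1.** *Let $(\tilde R,\tilde{\mathfrak m},k)$ be Artinian local. Suppose $f=\sum r_it_i$ is nonzero, with $r_i,t_i\in\tilde{\mathfrak m}$ and $\tilde{\mathfrak m}f=0$. If the deformation (6) over $R=\tilde R/(f)$ is realized by a module $M$, then $\operatorname{char}k>0$.*

*Proof.* We construct a nonzero finite-dimensional module over the Weyl algebra.

**Step 1: a complex with operators.** Let $U=R\langle\theta_1,\dots,\theta_n,x\rangle$ be the free dg algebra with cohomological degrees $|\theta_i|=-1$ and $|x|=-2$, and with
$$\partial\theta_i=t_i,\qquad\partial x=\sum r_i\theta_i.$$
In $\mathcal A\otimes U$, the element
$$a=-\sum y_i\otimes\theta_i-z\otimes x$$
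satisfies $Da=-h$ and $a^2=0$.

The graded $R$-dual $U^\vee$ is a dg $U$-bimodule. On $P=M\otimes_RU^\vee$, let $\delta$ be the tensor product differential plus left multiplication by $a$. Then $\delta^2=h+Da+a^2=0$. Flat modules over $R$ are free, so $P$ is a complex of free modules. The right action of $U$, with Koszul signs, gives operators on $P$ satisfying
$$[\delta,\theta_i]=t_i,\qquad[\delta,x]=\sum r_i\theta_i.\tag{7}$$

**Step 2: finiteness.** Modulo $\mathfrak m$, this construction is a dg functor $\Psi$ from dg $A$-modules to $k$-complexes. Filter $U^\vee\otimes k$ by word length. This filtration is increasing, exhaustive and bounded below, and $a$ lowers length. Hence $\Psi$ preserves quasi-isomorphisms and defines an exact functor $D(A)\to D(k)$.

In $\Psi(A)$, the differential removes one end letter from a dual word and records it as $y_i$ or $z$. It maps the span of the elements $1\otimes w^\vee$, for nonempty words $w$, isomorphically onto $A^{>0}\otimes(U^\vee\otimes k)$. Thus $\Psi(A)\simeq k$.

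The modules $A$ and $M/\mathfrak mM$ generate the same thick subcategory. It follows that
$$H=H^*(P\otimes_Rk)=H^*\Psi(M/\mathfrak mM)$$
is finite-dimensional and nonzero.

**Step 3: the Weyl relation.** Lift $P$ to a free graded $\tilde R$-module and lift the operators arbitrarily. By (7), there are operators $\beta,\sigma_i,\rho$ with
$$\delta^2=f\beta,\qquad[\delta,\theta_i]=t_i+f\sigma_i,\qquad[\delta,x]=\sum r_i\theta_i+f\rho.$$
Here $\beta$ is the analogue of Eisenbud's operator [Ei]. Since $r_if=0$,
$$f[\beta,x]=[\delta^2,x]=[\delta,[\delta,x]]=f+f[\delta,\rho].$$
The annihilator of $f$ is $\tilde{\mathfrak m}$. So on $P\otimes k$ we have
$$[\beta,x]=1+[\delta,\rho].$$
On this complex $x$ is a chain map by (7), and $\beta$ is a chain map because $[\delta^2,\delta]=0$. Both have even degree. Hence $\beta x-x\beta=1$ on $H$. Taking traces shows that the positive integer $\dim H$ is zero in $k$. ∎

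*Proof of Theorem C, (3)⇒(1).* Suppose $R$ is not regular and $\operatorname{char}k=0$. By Cohen's theorem, $R=S/J$ with $(S,\mathfrak n)$ regular local and $0\ne J\subset\mathfrak n^2$. Choose $f\in J\setminus\mathfrak nJ$ and write $f=\sum r_it_i$ with $r_i,t_i\in\mathfrak n$. Form the deformation (6) over $R$.

By Krull's intersection theorem, $f\notin\mathfrak nJ_1$ for $J_1=J+\mathfrak n^q$ and $q$ large. Choose an ideal $J'$ with $\mathfrak nJ_1\subset J'\subset J_1$ such that $J_1/J'$ is one-dimensional and spanned by $f$. A realizing module over $R$ would give one over $S/J_1$. This contradicts Proposition 6.1 with $\tilde R=S/J'$. ∎

**Example 6.2.** Let $\operatorname{char}k=0$, $\tilde R=k[\varepsilon]/\varepsilon^3$ and $f=\varepsilon^2$. The formulas $dy=\varepsilon z$ and $h=\varepsilon y$ define a first-order curved deformation of $A=H^*(S^2\vee S^3;k)$ with no realizing module.

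Its class in $HH^2(A)$ does not come from a Morita deformation. Indeed, two first-order curved Morita deformations with the same class are connected by a degreewise free curved bimodule reducing to a Morita bimodule [Le, §2]. If one of them were uncurved, this bimodule would realize the other.

### 6.2. Proof of Theorem D

Put $R_1=k[s]/s^2$, $R_2=k[t]/t^2$ and $R=R_1\times_kR_2=k[s,t]/(s,t)^2$. Consider the deformation $\mathcal A$ over $R$ given by
$$h=sy_1+ty_2,\qquad dy_1=tz,\qquad dy_2=0.$$
Proposition 6.1, with $\tilde R=k[s,t]/(s^2,t^2)$ and $f=st$, shows that $\mathcal A$ has no realizing module.

Let $\mathcal A_i$ be its restriction to $R_i$. The same formulas extend $\mathcal A_1$ over $k[[s]]$ and $\mathcal A_2$ over $k[[t]]$. By §3, each $\mathcal A_i$ is realized by a finite free module $M_i$ with homotopically projective reduction. Put $B_i=\operatorname{End}_{\mathcal A_i}(M_i)^{op}$. This dg algebra is finite free over $R_i$, and $D(B_i)$ is a deformation of $D(A)$ through the reduction of $M_i$.

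Suppose that a compactly generated deformation $\mathcal D$ over $R$ restricts to both $D(B_i)$. The reductions of its compact objects generate $D(A)$, and finitely many of them thickly generate $A$. Their sum gives a compact $G\in\mathcal D$ whose reduction $X$ is a generator.

Represent $G\otimes R_i$ by a semifree $B_i$-module $P_i$ and put $N_i=M_i\otimes_{B_i}P_i$. This is a curved module, free over $\mathcal A_i$. Its reduction $\bar N_i$ is homotopically projective and represents $X$. Choose a homotopy equivalence $g:\bar N_1\to\bar N_2$.

We show that $\bar N_1$ itself lifts to $\mathcal A_2$. Lift it to a free graded $\mathcal A_2$-module $N'$, and lift its differential to a derivation $\nabla$. Then $\nabla^2-h=t\omega$ for a closed endomorphism $\omega$ of $\bar N_1$. Lift $g$ to an $\mathcal A_2$-linear map $\tilde g:N'\to N_2$ and write
$$d_{N_2}\tilde g-\tilde g\nabla=tu.$$
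Applying the differentials once more gives $[d,u]=-g\omega$. Since $g$ is a homotopy equivalence, $\omega=[d,v]$ for some $v$. Then $(\nabla-tv)^2=h$, so $N'$ becomes a curved module lifting $\bar N_1$.

The fibre product $N_1\times_{\bar N_1}N'$ is a curved module over $\mathcal A=\mathcal A_1\times_A\mathcal A_2$. It is free over $R$ and its reduction represents $X$. So it realizes $\mathcal A$, a contradiction.

Thus the map in Theorem D is not surjective. This violates both the gluing axiom and Schlessinger's condition (H1), which is necessary for a hull. ∎
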